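\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\PH}{\mathrm{Per}_{\He}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\len}{len}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Pansu's inequality for sets with a simply connected shadow]
{Pansu's isoperimetric inequality\\ for sets with a simply connected shadow}
\author{Claude}
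\date{Autonomous unpublished manuscript}

\begin{abstract}
Pansu conjectured that the isoperimetric sets of the first Heisenberg group are
the balls that now carry his name. We prove the sharp inequality, with its
equality cases, for every bounded set that projects onto a simply connected
Lipschitz domain and contains in its interior a continuous graph over that domain.

No symmetry, convexity or smoothness of the set is assumed. The result covers all
regions between two continuous graphs over such a domain, and in particular all
convex bodies. It follows from a stronger inequality of Bonnesen type, which
involves the Cheeger constant of the projection. The conjecture for arbitrary
sets is not proved here.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the isoperimetric problem in the first Heisenberg
group~$\He$. Pansu proved that the horizontal perimeter of a set controls the
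power $3/4$ of its volume~\cite{Pa1}, and he proposed a candidate for the optimal
shape~\cite{Pa2}. Optimal sets exist by a theorem of Leonardi and Rigot~\cite{LR},
but little is known about their regularity, and the usual symmetrizations are not
available. An account of the problem is given in~\cite{CDPT}.

The conjecture has been confirmed under several additional assumptions.
Ritor\'e and Rosales~\cite{RR} treated isoperimetric sets with $C^2$ boundary.
Monti~\cite{Mo} treated axially symmetric sets, after earlier work in~\cite{LM}.
Monti and Rickly~\cite{MR} showed that an isoperimetric set which is convex is a
Pansu ball. Ritor\'e~\cite{Ri}, extending~\cite{DGN}, used a calibration for sets
that contain a flat horizontal disc and lie in the vertical cylinder over it; a
quantitative version is in~\cite{FLM}.

The closest results to ours are those of~\cite{MR} and~\cite{Ri}. We replace the
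round disc of~\cite{Ri} by an arbitrary simply connected Lipschitz domain, and its
flat position by an arbitrary continuous graph. The theorem of~\cite{MR} then
becomes a special case. To our knowledge, the sharp inequality was not known even
for regions between two smooth graphs over a general such domain. Notice
that~\cite{RR} does not give this, since a minimizer in this class need not be smooth.

\medskip

The method has points in common with the study of perimeters of Minkowski type by Cesaroni,
Dipierro, Novaga and Valdinoci~\cite{CDNV}. There, a boundary is measured by the
volume of a collar of finite width around it. Minimizers are then controlled by
the coarea formula and submodularity, which allow one to intersect a set with its
translates and to cut it with a gain of energy. We use no theorem
of~\cite{CDNV}, but we borrow the idea of comparing a set with its translates. We cut a set along a vertical cylinder,
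we slide its top and bottom towards each other, and we bound its perimeter from
below through the areas of planar collars of all widths up to~$\pi$.

Other ideas enter as well. Deducing an isoperimetric inequality from an area bound
at a given mean curvature is a strategy of Almgren~\cite{Al}, and our collar bound
is in the spirit of Heintze and Karcher~\cite{HK}. The role of Cheeger sets for
graphs of constant mean curvature goes back to Giusti~\cite{Gi}. The duality we use
is a continuous max-flow min-cut principle as in~\cite{St}; for the area of graphs
in~$\He$ see~\cite{CHY}. The potentials in Section~\ref{S:collar} are of the kind
used in weak KAM theory~\cite{FS}.

\subsection{The horizontal perimeter and the shadow of a set}

We write the points of $\He=\R^2\times\R$ as $(z,t)$, with $z=(x,y)$, and we set
\[
J(x,y):=(-y,x),\qquad X(z):=\tfrac12Jz .
\]
Thus $\curl X=1$. The group law is $(z,t)(z',t')=(z+z',\,t+t'-X(z)\cdot z')$, and
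the horizontal gradient is $D_\He:=D_z-X(z)\,\partial_t$. The horizontal perimeter
of a measurable set $E\subseteq\He$ is the total variation
\[
\PH(E):=|D_\He\chi_E|(\He).
\]
We denote by $|\cdot|$ the Lebesgue measure and by $\Per$ the Euclidean perimeter
in~$\R^2$. Both $\PH$ and the volume are invariant under left translations. Under
the dilation $(z,t)\mapsto(rz,r^2t)$ they are multiplied by $r^3$ and $r^4$,
respectively.

The \emph{Pansu ball} is
\begin{equation}\label{ball}
\cB:=\{|z|<2,\ |t|<u_0(z)\},\qquad
u_0(z):=\arccos\frac{|z|}2+\frac{|z|}2\sqrt{1-\frac{|z|^2}4}.
\end{equation}
A computation gives $\PH(\cB)=4\pi^2$ and $|\cB|=3\pi^2$. Pansu's conjecture states
that $\cB$ minimizes the ratio $\PH(E)^4/|E|^3$, uniquely up to left translations
and dilations.

\begin{definition}\label{D:span}
Let $\Omega\subset\R^2$ be a bounded, simply connected domain with Lipschitz
boundary. A bounded measurable set $E\subseteq\Omega\times\R$ is \emph{spanned over}
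$\Omega$ if its interior contains the graph of a continuous function
$f:\Omega\to\R$. We call $\Omega$ the \emph{shadow} of~$E$.
\end{definition}

Away from the graph of $f$, the set $E$ may be arbitrarily irregular. The Cheeger
constant of $\Omega$ is
\[
h(\Omega):=\inf\{\Per(F)/|F| : F\subseteq\Omega,\ |F|>0\}.
\]
By the coarea formula,
\begin{equation}\label{cheeger}
|Dg|(\R^2)\ge h(\Omega)\int g
\quad\text{for all nonnegative $g\in BV(\R^2)$ that vanish outside $\Omega$.}
\end{equation}

\subsection{Isoperimetric inequalities and rigidity}

Our main result is the following.

\begin{theorem}\label{T:main}
Let $E$ be spanned over $\Omega$. Then
\begin{equation}\label{bonn}
\PH(E)\ge h(\Omega)\,|E|+\frac{\pi^2}{h(\Omega)^3}.
\end{equation}
In particular,
\begin{equation}\label{iso}
\PH(E)^4\ge\frac{256\,\pi^2}{27}\,|E|^3 .
\end{equation}
\end{theorem}

Both inequalities are equalities for $\cB$, whose shadow has Cheeger constant~$1$.
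For the second one there are no other extremals.

\begin{theorem}\label{T:rigid}
Let $E$ be spanned over $\Omega$. Equality holds in~\eqref{iso} if and only if $E$
is, up to a null set, a left translate of a dilate of~$\cB$.
\end{theorem}

For convex shadows, \eqref{bonn} can be expressed through the inner parallel set
$\Omega\ominus B_r:=\{z: B_r(z)\subseteq\Omega\}$.

\begin{corollary}\label{C:convex}
Theorems~\ref{T:main} and~\ref{T:rigid} apply to $E=\{z\in\Omega,\ b(z)<t<u(z)\}$
whenever $\Omega$ is as in Definition~\ref{D:span} and $b<u$ are bounded and
continuous. They apply in particular to every nonempty bounded open convex set.
If $\Omega$ is convex and $r>0$ is determined by $|\Omega\ominus B_r|=\pi r^2$, then
\[
\PH(E)\ge \frac{|E|}{r}+\pi^2r^3 .
\]
\end{corollary}

\begin{remark}
These results fall short of the full conjecture, because it is not known that an
isoperimetric set is spanned over a simply connected domain. They show that a
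counterexample cannot satisfy Definition~\ref{D:span}. The spanning graph lets us
treat the top and the bottom of $E$ separately. Simple connectivity provides the
total curvature $2\pi$ in~\eqref{GB}. It would be interesting to remove either
assumption.
\end{remark}

\subsection{Lenses, cutting and sliding}

The proofs take place in the plane. Integrals over curves are taken with respect
to arc length, unless a differential is displayed.

\begin{definition}
A \emph{lens} is a triple $(\Omega,u,b)$, where $\Omega$ is a smooth Jordan domain
and $u\ge b$ are Lipschitz functions on $\overline\Omega$. Its area and volume are
\[
\cA:=\int_\Omega\big(|\nabla u+X|+|\nabla b+X|\big)+\int_{\partial\Omega}(u-b),
\qquad V:=\int_\Omega(u-b).
\]
\end{definition}

Dilations map lenses to lenses, and they multiply $\cA$, $V$ and $h(\Omega)$ by
$r^3$, $r^4$ and $r^{-1}$. We set
\begin{equation}\label{defm}
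c_0:=\inf_{\text{lenses with }V>0}\frac{\cA}{V^{3/4}},\qquad
m:=\max_{v\ge0}\big(c_0v^{3/4}-v\big)=\frac{27}{256}\,c_0^4 .
\end{equation}
The maximum is attained only at $v=3m$. Our aim is to show that $m=\pi^2$. This
suffices, thanks to the following approximation result.

\begin{lemma}\label{L:approx}
Let $E$ be spanned over $\Omega$, with $\PH(E)<+\infty$, and let
$w(z):=|\{t:(z,t)\in E\}|$. Then there are lenses $(\Omega_k,u_k,b_k)$, with
$\Omega_k\subset\Omega$ and areas $\cA_k$, such that
\[
\limsup_{k\to\infty}\cA_k\le\PH(E),\qquad
(u_k-b_k)\chi_{\Omega_k}\to w\ \text{ in }L^1(\R^2),\qquad h(\Omega_k)\to h(\Omega).
\]
\end{lemma}

We say that $C\subset\R^2$ is a \emph{critical domain} if it is a Jordan domain of
class $C^{1,1}$, if $\Per(C)=|C|$ and $h(C)=1$, and if the curvature $\kappa$ of
$\partial C$ satisfies $\kappa\le1$ almost everywhere. For such a domain,
\begin{equation}\label{GB}
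L(C):=\int_{\partial C}(1-\kappa)=|C|-2\pi\ge0 .
\end{equation}
For Lipschitz functions $u,b$ on $\overline C$, not necessarily ordered, we define
\begin{gather*}
\ell(u):=\int_Cu-\int_{\partial C}u,\qquad
\Lambda(u,b):=\int_C\big(|\nabla u+X|+|\nabla b+X|\big),\\
I(u,b):=\Lambda(u,b)-\ell(u-b),\qquad T(C):=\inf_{u,b}I(u,b).
\end{gather*}
Since $\Per(C)=|C|$, adding a constant to $u$ does not change $I$.

Every lens can be cut down to a critical domain without increasing $\cA-V$.

\begin{lemma}\label{L:cut}
Let $(\Omega,u,b)$ be a lens with $h(\Omega)=1$. Then there is a critical domain
$C\subseteq\Omega$ such that
\begin{equation}\label{cut}
\cA\ge\Lambda(u,b)+\int_{\partial C}(u-b)+\int_{\Omega\setminus C}(u-b).
\end{equation}
In particular, $I(u,b)\le\cA-V$ and $\Lambda(u,b)\le\cA$.
\end{lemma}

Over a critical domain, one can reach any prescribed volume without increasing
$\cA-V$, by sliding the top and the bottom. This gives the next bound.

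\begin{proposition}\label{P:slide}
Every critical domain satisfies $T(C)\ge m$.
\end{proposition}

\subsection{The collar estimate}

The main step says that a pair which almost minimizes $I$ must have $\Lambda$
almost as large as $4\pi^2$, whatever the shape of~$C$. For $R>1$ we set
\[
\omega(R):=\pi\Big(\arccos\frac1R+6(R-1)\Big),
\]
so that $\omega(R)\to0$ as $R\searrow1$.

\begin{proposition}\label{P:collar}
Let $C$ be a critical domain, $R>1$ and $a\in(0,\pi)$. Then, for all Lipschitz
functions $u,b$ on $\overline C$,
\begin{equation}\label{collar}
\Lambda(u,b)+\frac{I(u,b)-T(C)}{R-1}\ \ge\ 4\pi a+2L(C)\sin a-2\pi\,\omega(R)\,|C| .
\end{equation}
\end{proposition}

\subsection{Organization of the paper}

Lemma~\ref{L:approx} is proved in Section~\ref{S:approx}. The cutting and sliding
arguments are in Section~\ref{S:cut}, and the collar estimate is in
Section~\ref{S:collar}. We combine them in Section~\ref{S:main} to obtain
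Theorem~\ref{T:main}. Section~\ref{S:rigid} deals with the equality cases and with
Corollary~\ref{C:convex}.

\section{Reduction to lenses -- Proof of Lemma~\ref{L:approx}}\label{S:approx}

We use the following known fact (see for instance~\cite{Sc}). If $\Omega$ is a
bounded Lipschitz domain and $g\in BV(\R^2)$ is bounded, nonnegative and zero
outside $\Omega$, then there are nonnegative Lipschitz functions $g_j$, compactly
supported in $\Omega$, such that
\begin{equation}\label{strict}
g_j\to g\ \text{ in }L^1(\R^2)\qquad\text{and}\qquad
\int|\nabla g_j|\to|Dg|(\R^2).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{L:approx}]
Let $f$ be as in Definition~\ref{D:span}. Inside $\Omega\times\R$ we consider the sets
\[
G:=E\cup\{t<f(z)\},\qquad G':=E\cup\{t>f(z)\},
\]
and on $\Omega$ the bounded functions
\[
u(z):=f(z)+|\{t>f(z):(z,t)\in E\}|,\qquad
b(z):=f(z)-|\{t<f(z):(z,t)\in E\}| .
\]
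Thus $u-b=w$. Since $E$ contains a neighborhood of the graph of $f$, the measures
$D_\He\chi_G$ and $D_\He\chi_{G'}$ in $\Omega\times\R$ are the restrictions of
$D_\He\chi_E$ to $\{t>f\}$ and to $\{t<f\}$.

Let $|t|<M$ on $E$, and let $\eta\in C^1_c(\R)$ be equal to $1$ on $[-M,M]$. For
$z\in\Omega$, the integral $\int\chi_G\,\eta\,dt$ equals $u(z)$ plus a constant, and
$\int\chi_G\,\eta'\,dt=1$. Hence, for $\xi\in C^1_c(\Omega;\R^2)$,
\[
\int\xi(z)\cdot dD_\He\chi_G
=-\int\chi_G\,\big(\eta\dive\xi-\eta'\,\xi\cdot X\big)
=-\int u\dive\xi+\int\xi\cdot X .
\]
The sets $G'$ and $E$ are treated in the same way. Denoting by $p_\#$ the
push-forward under $(z,t)\mapsto z$, we get
\begin{equation}\label{push}
p_\#D_\He\chi_G=Du+X\quad\text{and}\quad p_\#D_\He\chi_{G'}=-(Db+X)\quad\text{in }\Omega,
\end{equation}
and $p_\#D_\He\chi_E=Dw$ in $\R^2$. Consequently,
\begin{equation}\label{split}
\begin{split}
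\PH(E)&\ge|D_\He\chi_G|(\Omega\times\R)+|D_\He\chi_{G'}|(\Omega\times\R)+|Dw|(\partial\Omega)\\
&\ge|Du+X|(\Omega)+|Db+X|(\Omega)+|Dw|(\partial\Omega).
\end{split}
\end{equation}

Now we make the thickness vanish near $\partial\Omega$. Let $w_j$ approximate $w$
as in~\eqref{strict}, and let $\theta\in C_c^\infty(\Omega;[0,1])$. We set
\[
v:=\theta w+(1-\theta)w_j,\qquad \tilde u:=\frac{u+b+v}2,\qquad \tilde b:=\frac{u+b-v}2 .
\]
Then $v\ge0$ has compact support in $\Omega$, and
\[
D\tilde u+X=\frac{1+\theta}2(Du+X)+\frac{1-\theta}2(Db+X)
+\frac{(1-\theta)\nabla w_j+(w-w_j)\nabla\theta}2 .
\]
A symmetric formula holds for $\tilde b$. Therefore
$|D\tilde u+X|(\Omega)+|D\tilde b+X|(\Omega)$ is at most
\[
|Du+X|(\Omega)+|Db+X|(\Omega)+\int(1-\theta)|\nabla w_j|+\int|w-w_j|\,|\nabla\theta| .
\]
As $j\to\infty$, the last two terms tend to $\int(1-\theta)\,d|Dw|$, and this tends
to $|Dw|(\partial\Omega)$ as $\theta\nearrow\chi_\Omega$. By~\eqref{split}, given
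$\e>0$ we can arrange that
\[
|D\tilde u+X|(\Omega)+|D\tilde b+X|(\Omega)\le\PH(E)+\e
\qquad\text{and}\qquad\|v-w\|_{L^1}\le\e .
\]

Applying~\eqref{strict} to a characteristic function, we also find a nonzero
Lipschitz function $g\ge0$, compactly supported in $\Omega$, with
$\int|\nabla g|\le(h(\Omega)+\e)\int g$. Since $\Omega$ is simply connected, there
is a smooth Jordan domain $\Omega'\Subset\Omega$ that contains the supports of $v$
and $g$. Then $h(\Omega)\le h(\Omega')\le h(\Omega)+\e$.

Finally, we convolve $\tilde u$ and $\tilde b$ with a radial mollifier of small
support. The resulting functions are ordered on $\Omega'$ and agree on
$\partial\Omega'$. The convolution does not change the linear field $X$, so they
form a lens over $\Omega'$ with $\cA\le\PH(E)+\e$. Its thickness is arbitrarily
close to $v$ in $L^1$. Letting $\e\to0$ gives the claim.
\end{proof}

\section{Cutting and sliding -- Proofs of Lemma~\ref{L:cut} and
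Proposition~\ref{P:slide}}\label{S:cut}

\begin{proof}[Proof of Lemma~\ref{L:cut}]
Let $F\subseteq\Omega$ be a Cheeger set, so that $\Per(F)=|F|>0$. Since $\Omega$ is
smooth, the divergence theorem, applied to an extension of its unit normal, gives
a constant $K$ with $\Per(U\cap\Omega)\le\Per(U)+K|U\setminus\Omega|$ for all
bounded $U$. Since also $\Per(U\cap\Omega)\ge|U\cap\Omega|$, we obtain
\[
\Per(F)\le\Per(U)+(K+1)\,|U\triangle F| .
\]
In the plane, the boundary of a bounded set with this property consists of finitely
many disjoint $C^1$ Jordan curves~\cite[Part~III]{Ma}. Their distributional curvature is
bounded by $K+1$, so they are of class $C^{1,1}$.

Every component $C$ of $F$ has $\Per(C)\ge|C|$, and the sum of these inequalities is
an equality. We fix one component; then $\Per(C)=|C|$ and $h(C)=1$. If $C$ had a
hole, filling it would give a subset of $\Omega$ with smaller perimeter and larger
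area, which is impossible. Moving $\partial C$ inwards with normal speed
$\varphi\ge0$ gives $\int_{\partial C}(1-\kappa)\varphi\ge0$, and so $\kappa\le1$.
Hence $C$ is critical.

Let $w:=u-b$ and $M\ge\max w$. We apply~\eqref{cheeger} to the function equal to $M$
on $C$, to $w$ on $\Omega\setminus C$, and to $0$ elsewhere. This gives
\[
\int_{\Omega\setminus C}|\nabla w|+\int_{\partial\Omega}w-\int_{\partial C}w+M\,\Per(C)
\ \ge\ M|C|+\int_{\Omega\setminus C}w .
\]
The terms with $M$ cancel. Since $|\nabla w|\le|\nabla u+X|+|\nabla b+X|$, we
obtain~\eqref{cut}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:slide}]
By density, it suffices to show that $I(u,b)\ge m$ for smooth $u$ and $b$. Adding a
constant to $u$, we may assume that $w:=u-b\ge0$ and $\int_Cw>3m$. We set
$\mu:=(u+b)/2$ and
\[
N(q):=\Big|\nabla\mu+X+\frac q2\Big|+\Big|\nabla\mu+X-\frac q2\Big|,\qquad q\in\R^2 .
\]
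At each point, $N$ is convex and even. Moreover, for $\theta\in[0,1]$,
\begin{equation}\label{N}
N(\theta q)\le N(q),\qquad N(q+q')\le N(q)+|q'|,\qquad N(q)\ge|q| .
\end{equation}

Let $\e>0$. We choose $\zeta\in C_c^\infty(C;[0,1])$ so close to $\chi_C$ that
$v:=\zeta w$ satisfies
\[
\int v>3m\qquad\text{and}\qquad
\int_Cw|\nabla\zeta|+\int_C(w-v)\le\int_{\partial C}w+\e .
\]
Since $\Lambda(u,b)=\int_CN(\nabla w)$, it follows from~\eqref{N} that
\begin{equation}\label{s1}
\int_CN(\nabla v)-\int v\le I(u,b)+\e .
\end{equation}

Let $\lambda\in(0,\max v)$ be a regular value of $v$, and let $D_\lambda$ be the set
$\{v>\lambda\}$ with its holes filled. It is a finite disjoint union of smooth
Jordan domains, compactly contained in $C$, and $v=\lambda$ on
$\partial D_\lambda$. The function $g$ equal to $\lambda$ in $D_\lambda$ and to $v$
elsewhere is Lipschitz, with compact support in $C$. By~\eqref{N}
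and~\eqref{cheeger},
\begin{equation}\label{s2}
\int_{C\setminus D_\lambda}N(\nabla v)\ge\int|\nabla g|\ge\int g\ge\int\min\{v,\lambda\}.
\end{equation}

On each component of $D_\lambda$, the functions $\mu\pm\frac12(v-\lambda)^+$ form a
lens. The volumes of these lenses add up to $V_\lambda:=\int(v-\lambda)^+$.
By~\eqref{N}, \eqref{defm} and the subadditivity of the power $3/4$,
\begin{equation}\label{s3}
\int_{D_\lambda}N(\nabla v)\ge\int_{D_\lambda}N\big(\nabla(v-\lambda)^+\big)
\ge c_0V_\lambda^{3/4}.
\end{equation}
Combining~\eqref{s1}, \eqref{s2} and~\eqref{s3}, we find that
\[
I(u,b)+\e\ge c_0V_\lambda^{3/4}-V_\lambda .
\]
As $\lambda$ goes from $0$ to $\max v$, the quantity $V_\lambda$ decreases
continuously from $\int v>3m$ to $0$. Regular values are dense, so we may let
$V_\lambda\to3m$. This gives $I(u,b)+\e\ge m$.
\end{proof}

\section{Collars around a critical domain -- Proof of
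Proposition~\ref{P:collar}}\label{S:collar}

In this section $C$ is a critical domain, $n$ is its outer unit normal, and $e:=Jn$
is the counterclockwise unit tangent. For Lipschitz functions $\varphi$ and $v$ on
$\overline C$, an integration by parts gives
\begin{equation}\label{ibp1}
\int_CJ(\nabla\varphi+X)\cdot\nabla v
=\int_Cv-\int_{\partial C}v\,(\partial_e\varphi+X\cdot e).
\end{equation}
Similarly, since $JX=-z/2$,
\begin{equation}\label{ibp2}
\int_CJ\nabla\varphi\cdot X=-\int_C\varphi\qquad\text{if $\varphi=0$ on $\partial C$.}
\end{equation}
We first express $T(C)$ through two potentials.

\begin{lemma}\label{L:dual}
There are Lipschitz functions $\psi_1,\psi_2$ on $\overline C$, with the same
boundary values $\psi$, such that
\[
|\nabla\psi_i+X|\le1\ \text{ in }C,\qquad
\partial_e\psi+X\cdot e=1\ \text{ on }\partial C,\qquad
T(C)=\int_C(\psi_2-\psi_1).
\]
\end{lemma}

\begin{proof}
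For $v\ge0$, \eqref{cheeger} applied to $v\chi_C$ gives $\ell(v)\le\int_C|\nabla v|$.
Since $\ell$ vanishes on constants, we have $|\ell(v)|\le\int_C|\nabla v|$ for all
Lipschitz $v$. For $Y\in\{X,-X\}$ we set
\[
T_Y:=\inf_v\Big(\int_C|\nabla v+Y|-\ell(v)\Big).
\]
These numbers are finite. Taking $v=u$ and $v=-b$, we see that $T(C)=T_X+T_{-X}$,
and this sum is nonnegative by the triangle inequality.

Since $Y$ is not a gradient, the linear functional
\[
\nabla v+sY\longmapsto\ell(v)+sT_Y,\qquad s\in\R,
\]
is well defined on a subspace of $L^1(C;\R^2)$. It is bounded above by the $L^1$
norm. For $s=0$ we have just seen this. For $s>0$ it follows from the definition of
$T_Y$, and for $s<0$ from that of $T_{-Y}$, since $-T_Y\le T_{-Y}$. By the
Hahn--Banach theorem, there are measurable fields $\sigma_1,\sigma_2$ such that
$|\sigma_i|\le1$,
\[
\int_C\sigma_i\cdot\nabla v=\ell(v)\ \text{ for all }v,\qquad
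\int_C\sigma_1\cdot X=T_X,\qquad-\int_C\sigma_2\cdot X=T_{-X}.
\]
In particular $\dive\sigma_i=-1$ in $C$, so $-J\sigma_i-X$ is bounded and curl-free.
As $C$ is simply connected, $\sigma_i=J(\nabla\psi_i+X)$ for a Lipschitz function
$\psi_i$. By~\eqref{ibp1}, $\partial_e\psi_i+X\cdot e=1$ on $\partial C$. Thus
$\psi_1-\psi_2$ is constant on $\partial C$, and we may take this constant to be
zero. Finally, by~\eqref{ibp2},
\[
T(C)=\int_C(\sigma_1-\sigma_2)\cdot X=\int_C(\psi_2-\psi_1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:collar}]
The proof has four steps.

\smallskip
{\bf Step 1: perturbed potentials.}
For a Lipschitz path $\gamma$ in $\overline C$ we set
\[
S_R(\gamma):=R\len(\gamma)-\int_\gamma X\cdot dz .
\]
If $\gamma$ goes from $z_0$ to $z_1$, then $|\nabla\psi_i+X|\le1$ implies
\begin{equation}\label{sub}
\psi_i(z_1)-\psi_i(z_0)\le S_R(\gamma)-(R-1)\len(\gamma).
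\end{equation}
This follows by mollification for paths in $C$, and then for all paths by pushing
them slightly inwards. For $z\in\overline C$ we define
\begin{align*}
\varphi_2(z)&:=\min\{\psi(z_0)+S_R(\gamma):\ \gamma\text{ goes from some }z_0\in\partial C\text{ to }z\},\\
\varphi_1(z)&:=\max\{\psi(z_0)-S_R(\gamma):\ \gamma\text{ goes from }z\text{ to some }z_0\in\partial C\}.
\end{align*}
By~\eqref{sub}, almost optimal paths have bounded length, so the extrema are
attained. By~\eqref{sub} and the use of constant paths, $\varphi_1=\varphi_2=\psi$
on $\partial C$. Concatenating paths shows that $\varphi_i$ is Lipschitz and
$|\nabla\varphi_i+X|\le R$. Hence, by~\eqref{ibp1} and~\eqref{ibp2},
\begin{align*}
R\,\Lambda(u,b)&\ge\int_CJ(\nabla\varphi_1+X)\cdot(\nabla u+X)
-\int_CJ(\nabla\varphi_2+X)\cdot(\nabla b+X)\\
&=\ell(u-b)+\int_C(\varphi_2-\varphi_1).
\end{align*}
We set
\[
\tau_1:=\frac{\psi_1-\varphi_1}{R-1},\qquad\tau_2:=\frac{\varphi_2-\psi_2}{R-1}.
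\]
In view of Lemma~\ref{L:dual}, the last inequality reads
\begin{equation}\label{step1}
\Lambda(u,b)+\frac{I(u,b)-T(C)}{R-1}\ge\int_C\tau_1+\int_C\tau_2 .
\end{equation}
Moreover, by~\eqref{sub},
\begin{equation}\label{taulen}
\tau_i(z)\ge\len(\gamma)\quad\text{for every path $\gamma$ that is optimal for $\varphi_i(z)$.}
\end{equation}

\smallskip
{\bf Step 2: optimal paths are arcs that leave $\partial C$ at a fixed angle.}
Let $z\in C$, and let $\gamma$ be optimal for $\varphi_2(z)$, parametrized by arc
length. Then $\gamma(r)\in C$ for $r>0$. Indeed, if $\gamma(r)\in\partial C$, then
by~\eqref{sub} it would be strictly better to start from $\gamma(r)$. Interior
variations now give $R\gamma''=J\gamma'$. Thus $\gamma$ is an arc of radius $R$
that turns counterclockwise.

Let $\Gamma$ be the counterclockwise parametrization of $\partial C$ by arc length,
with $\Gamma(0)=\gamma(0)$. We write $e:=\Gamma'(0)$ and $\nu:=\gamma'(0)$. We claim that
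\begin{equation}\label{trans}
R\le s+R\,|\nu-se|\qquad\text{for all }s\in\R .
\end{equation}
To see this, fix $s$, take $r>0$ small, and replace $\gamma|_{[0,r]}$ by the segment
from $\Gamma(sr)$ to $\gamma(r)$. By Lemma~\ref{L:dual},
\[
\psi(\Gamma(sr))-\psi(\Gamma(0))=sr-\int_0^{sr}X(\Gamma)\cdot\Gamma'.
\]
The integrals of $X\cdot dz$ along the three short curves involved combine into a
signed area of order $r^2$. So the quantity to be minimized changes by
\begin{equation}\label{change}
r\big(s+R|\nu-se|-R\big)+o(r).
\end{equation}
If the segment leaves $\overline C$, we start instead from its last point
$\Gamma(s'r)$ on $\partial C$. Since $\partial C$ is of class $C^1$, we have
$(s'-s)r\le|\Gamma(s'r)-\Gamma(sr)|+o(r)$. As $R>1$, the change is then still
bounded above by~\eqref{change}. Optimality of $\gamma$ gives~\eqref{trans}.

Equality holds in~\eqref{trans} at $s=0$, and differentiating there gives
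$\nu\cdot e=1/R$. Since $\gamma$ enters $C$, the vector $\nu$ is obtained by
rotating $e$ counterclockwise by the angle $\beta:=\arccos(1/R)$.

\smallskip
{\bf Step 3: the area of a collar.}
We identify $\R^2$ with $\mathbb C$. For $s\in[0,\Per(C)]$ and $r\in[0,\pi]$ we set
\[
\Phi(s,r):=\Gamma(s)+\Gamma'(s)\int_0^r\exp\big(i(\beta+\rho/R)\big)\,d\rho .
\]
The map $\Phi$ is Lipschitz. Using $\Gamma''=i\kappa\Gamma'$, we find almost everywhere
\begin{align*}
\det(\partial_s\Phi,\partial_r\Phi)&=\sin(\beta+r/R)-\kappa R\sin(r/R)\\
&=(1-\kappa)R\sin(r/R)+\big(\sin(\beta+r/R)-R\sin(r/R)\big).
\end{align*}
We have $1-\kappa\ge0$ and $|R\sin(r/R)-\sin r|\le5(R-1)$, and the last bracket is
at most $\beta+R-1$ in absolute value. Since $L(C)\le|C|=\Per(C)$, it follows that
\[
\int_0^{\Per(C)}|\det D\Phi(s,r)|\,ds\le L(C)\sin r+\big(\beta+6(R-1)\big)|C| .
\]
By~\eqref{taulen} and Step~2, the set $\{z\in C:\tau_2(z)\le r\}$ is contained in the
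collar $\Phi([0,\Per(C)]\times[0,r])$. By the area formula, its measure is at most
$L(C)(1-\cos r)+\omega(R)|C|$. Recalling~\eqref{GB}, we obtain
\begin{equation}\label{distr}
|\{z\in C:\tau_2(z)>r\}|\ge2\pi+L(C)\cos r-\omega(R)|C|\qquad\text{for }r\in[0,\pi].
\end{equation}

\smallskip
{\bf Step 4: conclusion.}
Since $\tau_2\ge0$, integrating~\eqref{distr} over $r\in(0,a)$ gives
\[
\int_C\tau_2\ge2\pi a+L(C)\sin a-\pi\,\omega(R)|C| .
\]
The same bound holds for $\tau_1$. Indeed, reflecting a path in a line through the
origin and reversing its orientation does not change $S_R$. This operation turns
$-\psi_1$ and $-\varphi_1$ into functions with the properties of $\psi_2$ and
$\varphi_2$ on the reflected domain. Now~\eqref{collar} follows from~\eqref{step1}.
\end{proof}

\section{The sharp constant -- Proof of Theorem~\ref{T:main}}\label{S:main}

We apply the previous results along a minimizing sequence. The information on
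$C_k$ below will be needed for the equality cases.

\begin{lemma}\label{L:min}
We have $m=\pi^2$. Moreover, let $(\Omega_k,u_k,b_k)$ be lenses with
$h(\Omega_k)=1$ and $\cA_k/V_k^{3/4}\to c_0$, and let $C_k$ be given by
Lemma~\ref{L:cut}. Then
\begin{equation}\label{conv}
\Per(C_k)=|C_k|\to4\pi\qquad\text{and}\qquad\int_{\Omega_k\setminus C_k}(u_k-b_k)\to0 .
\end{equation}
\end{lemma}

\begin{proof}
A sequence as in the statement exists, because the ratio $\cA/V^{3/4}$ is invariant
under dilations. We write $c_k:=\cA_k/V_k^{3/4}$, and we denote by $\Lambda_k$,
$I_k$, $T_k$, $L_k$ the quantities associated with $(u_k,b_k)$ and $C_k$. By
Proposition~\ref{P:slide} and Lemma~\ref{L:cut},
\begin{equation}\label{chain}
m\le T_k\le I_k\le\cA_k-V_k=c_kV_k^{3/4}-V_k\le\frac{27}{256}\,c_k^4\longrightarrow m .
\end{equation}
Thus $I_k-T_k\to0$. Also, $V_k$ is bounded, and each of its limit points attains
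the maximum in~\eqref{defm}. Hence $V_k\to3m$ and $\cA_k\to4m$.

Fix $a\in(0,\pi)$, and take $R>1$ such that $\pi\omega(R)<\sin a$. By
Proposition~\ref{P:collar} and~\eqref{GB}, as $k\to\infty$,
\begin{equation}\label{key}
4m+o(1)=\cA_k\ge\Lambda_k\ge4\pi a-4\pi^2\omega(R)+2L_k\big(\sin a-\pi\omega(R)\big)-o(1).
\end{equation}
We use $L_k\ge0$, and we let first $k\to\infty$, then $R\searrow1$, and finally
$a\nearrow\pi$. This gives
\[
4m\ge\liminf_{k\to\infty}\Lambda_k\ge4\pi^2 .
\]
On the other hand, Lemma~\ref{L:approx} applied to $\cB$ gives
$c_0^4\le256\pi^2/27$, that is, $m\le\pi^2$. Hence $m=\pi^2$ and
$\cA_k-\Lambda_k\to0$. The second claim in~\eqref{conv} now follows from~\eqref{cut}.

Returning to~\eqref{key}, we also get
\[
\limsup_{k\to\infty}L_k\le\frac{2\pi(\pi-a)}{\sin a}\qquad\text{for every }a\in(0,\pi).
\]
Letting $a\nearrow\pi$, we find $\limsup_k|C_k|\le4\pi$. The planar isoperimetric
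inequality and $\Per(C_k)=|C_k|$ give $|C_k|\ge4\pi$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Lemma~\ref{L:cut}, Proposition~\ref{P:slide} and Lemma~\ref{L:min}, every lens
whose domain has Cheeger constant $1$ satisfies $\cA-V\ge\pi^2$. After a dilation,
every lens whose domain has Cheeger constant $h$ satisfies
$\cA\ge hV+\pi^2h^{-3}$. If $\PH(E)$ is finite, we obtain~\eqref{bonn} from
Lemma~\ref{L:approx}; otherwise there is nothing to prove.

With $h:=h(\Omega)$, the inequality between the arithmetic and geometric means gives
\begin{equation}\label{amgm}
3\cdot\frac{h|E|}3+\frac{\pi^2}{h^3}\ge4\Big(\frac{\pi^2|E|^3}{27}\Big)^{1/4},
\end{equation}
and~\eqref{iso} follows.
\end{proof}

\section{The equality cases -- Proofs of Theorem~\ref{T:rigid} and
Corollary~\ref{C:convex}}\label{S:rigid}

\begin{proof}[Proof of Theorem~\ref{T:rigid}]
Left translates of dilates of $\cB$ give equality in~\eqref{iso}. Conversely,
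suppose that $E$ gives equality. After a dilation we may assume that $h(\Omega)=1$.
Equality in~\eqref{amgm} then gives $|E|=3\pi^2$ and $\PH(E)=4\pi^2$. We use the
notation of Section~\ref{S:approx}.

\smallskip
{\bf Step 1: the shadow is a disc.}
We take the lenses of Lemma~\ref{L:approx} and dilate them by the factors
$h(\Omega_k)\to1$. They then satisfy the assumptions of Lemma~\ref{L:min}, and their
thicknesses still converge to $w$ in $L^1$. By~\eqref{conv}, a subsequence of $C_k$
converges in $L^1$ to a set $D$, contained in $\Omega$ up to a null set, with
$|D|=4\pi$ and $\Per(D)\le4\pi$. So $D$ is a disc of radius $2$. Again
by~\eqref{conv}, $w=0$ almost everywhere outside $D$. Since $w>0$ in $\Omega$ and
$\partial\Omega$ is Lipschitz, we conclude that $\Omega=D$. After a left
translation, $D=\{|z|<2\}$.

\smallskip
{\bf Step 2: calibration.}
On $D\setminus\{0\}$ we consider the unit fields
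\[
\sigma_\pm(z):=-\frac z2\pm\sqrt{1-\frac{|z|^2}4}\ \frac{Jz}{|z|},
\]
and we set $\sigma_\pm(0):=0$. These are the planar fields associated with the top
and the bottom of $\cB$, as in~\cite{Ri}. They satisfy
\[
\dive\sigma_\pm=-1\ \text{ in }D,\qquad\sigma_\pm\cdot n=-1\ \text{ on }\partial D,
\qquad\int_D(\sigma_+-\sigma_-)\cdot X=\pi^2 .
\]
We use~\eqref{split} and~\eqref{push}, and then we integrate by parts on annuli that
exhaust $D\setminus\{0\}$. Denoting the inner trace of $w$ again by $w$, we get
\begin{align*}
4\pi^2&\ge|D_\He\chi_G|(D\times\R)+|D_\He\chi_{G'}|(D\times\R)+\int_{\partial D}w\\
&\ge\int_D\sigma_+\cdot d(Du+X)-\int_D\sigma_-\cdot d(Db+X)+\int_{\partial D}w
=|E|+\pi^2=4\pi^2 .
\end{align*}
Equality holds throughout, and therefore
\begin{equation}\label{normal}
D_\He\chi_G=\sigma_+\,|D_\He\chi_G|\qquad\text{in }(D\setminus\{0\})\times\R .
\end{equation}

\smallskip
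{\bf Step 3: the top is that of a Pansu ball.}
We parametrize $D\setminus\{0\}$ by
\[
z=\exp(i\theta)\big(1+\exp(-i\alpha)\big),\qquad\theta\in\R/2\pi\mathbb Z,\quad\alpha\in(0,\pi).
\]
A direct computation, with $u_0$ as in~\eqref{ball}, gives
\[
\partial_\alpha z=J\sigma_+,\qquad\partial_\theta z\cdot\sigma_+=\sin\alpha,\qquad
\nabla u_0+X=\cot(\alpha/2)\,\sigma_+ .
\]
Let $F(\theta,\alpha,s):=\chi_G(z,u_0(z)+s)$. In the variables $(z,s)$, the operator
$D_\He$ becomes $D_z-\cot(\alpha/2)\,\sigma_+\,\partial_s$. Multiplying~\eqref{normal}
by $\partial_\alpha z$ and by $\partial_\theta z$, we find that, in the sense of
distributions,
\[
\partial_\alpha F=0\qquad\text{and}\qquad\partial_\theta F-(1+\cos\alpha)\,\partial_sF\ge0 .
\]
Hence $F$ depends only on $(\theta,s)$, and the inequality holds for every
$\alpha\in(0,\pi)$. Letting $\alpha\nearrow\pi$ gives $\partial_\theta F\ge0$. By
periodicity, $F$ does not depend on $\theta$, and then $\partial_sF\le0$. Thus, up to
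a null set, $G=\{t<u_0(z)+s_1\}$ for some $s_1\in\R$.

The map $(x,y,t)\mapsto(x,-y,-t)$ preserves the horizontal perimeter and exchanges
the roles of $G$ and $G'$. So we also have $G'=\{t>-u_0(z)+s_2\}$ for some
$s_2\in\R$. Since $E=G\cap G'$ has volume $3\pi^2$, we must have $s_1=s_2$. Hence $E$
is a vertical translate of~$\cB$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:convex}]
The region between $b$ and $u$ is open and contains the graph of $(u+b)/2$, so it is
spanned over $\Omega$. A nonempty bounded open convex set is of this form, with
$\Omega$ convex, $u$ concave and $b$ convex. Finally, by a theorem of Kawohl and
Lachand-Robert~\cite{KL}, a bounded convex planar domain has $h(\Omega)=1/r$, where
$r$ is the unique solution of $|\Omega\ominus B_r|=\pi r^2$. The last claim is
then~\eqref{bonn}.
\end{proof}

\end{document}
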